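\documentclass[11pt,leqno]{amsart}
\usepackage[margin=2.54cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumitem,parskip,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}\newcommand{\B}{\mathcal B}\newcommand{\K}{\mathcal K}
\newcommand{\G}{\mathcal G}\newcommand{\M}{\mathcal M}\newcommand{\E}{\mathcal E}
\newcommand{\Ha}{\mathcal H}\newcommand{\Sp}{\mathbb S}\newcommand{\sH}{\mathsf H}
\newcommand{\sfb}{\mathsf b}\newcommand{\sw}{\mathsf w}\newcommand{\sn}{\mathsf n}
\newcommand{\sz}{\mathsf z}\newcommand{\fa}{\mathfrak a}\newcommand{\fF}{\mathfrak F}
\newcommand{\fS}{\mathfrak S}\newcommand{\fh}{\mathfrak h}\newcommand{\fd}{\mathfrak d}
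\newcommand{\fr}{\mathfrak r}\newcommand{\eps}{\varepsilon}\newcommand{\vt}{\vartheta}
\newcommand{\mb}[1]{\llbracket #1\rrbracket}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}

\title[Analyticity of branch sets]{Analyticity of the Branch Set of Two-Valued Minimal Graphs up to Codimension Three, with Applications to Stable Minimal Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that the branch set of a two-valued $C^{1,\alpha}$ function with stationary graph, in any dimension $n\geq3$ and any codimension, is a real analytic $(n-2)$-dimensional submanifold outside a closed set of Hausdorff dimension at most $n-3$. The same holds for two-valued $C^1$ harmonic functions. The bound is sharp, and it settles a conjecture of Krummel for these two classes. The exceptional set was not previously known to be $\Ha^{n-2}$-null.

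It follows that, in the region of density less than three, a limit of stable minimal immersed hypersurfaces is a branched immersion with analytic branch locus outside a closed set of dimension at most $n-3$. The main step is a unique continuation theorem for branch sets.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Two-Valued Minimal Graphs and Harmonic Functions}
Let $n\geq3$ and $k\geq1$, and let $u:B_1\to\A_2(\R^k)$ be a two-valued $C^1$ function on the unit ball of $\R^n$. Write $u=\mb{u_a+v}+\mb{u_a-v}$, where $u_a$ is the average and $v$ is defined up to sign. The \emph{critical set} $\K_u:=\{v=0,\,Dv=0\}$ contains the \emph{branch set} $\B_u$, which consists of the points near which $u$ is not a sum of two $C^1$ functions. We call $u$ a \emph{solution} if $v\not\equiv0$ and either $u$ is $C^{1,\alpha}$ and its graph is a stationary varifold, or $u$ is a two-valued $C^1$ harmonic function in the sense of \cite{Sta}.

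Simon and Wickramasekera \cite{SW} proved that $\dim_\Ha\K_u\leq n-2$, by attaching a frequency $\mathcal N(x)\geq3/2$ to each $x\in\K_u$. Krummel and Wickramasekera \cite{KW13,KW21} proved that $\B_u$ is countably $(n-2)$-rectifiable. Stanbury \cite{Sta} showed that $C^1$ regularity suffices in the harmonic case, where he also proved that $\B_u$ has locally finite $\Ha^{n-2}$ measure and extended rectifiability to every multiplicity.

Rectifiability does not describe $u$ in a neighbourhood of a typical branch point. The obstacle is that a branch locus of high frequency can split into several strands of lower frequency, and these could rejoin along a Cantor set of positive measure. Krummel \cite{Kru} proved that $\B_u$ is analytic wherever the frequency is locally constant, which is on a relatively open and dense subset. He conjectured that the rest of $\B_u$ is $\Ha^{n-2}$-null, or even of dimension at most $n-3$. Our main theorem is the stronger form of this conjecture.

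\begin{thm}\label{main}
Let $u$ be a solution. There is a relatively closed set $\mathcal J_u\subseteq\K_u$ with
\[\dim_\Ha\mathcal J_u\leq n-3\]
such that $\K_u\setminus\mathcal J_u$ is an embedded real analytic $(n-2)$-dimensional submanifold. On this submanifold the frequency is locally constant with values in $\{\frac32,2,\frac52,\dots\}$, and the branch points are the points where it is not an integer.
\end{thm}

Near a point of $\B_u\setminus\mathcal J_u$, the function $u$ therefore lifts to the double cover of a ball branched along an analytic $(n-2)$-disc, and the lift is smooth off that disc. We call such a point a \emph{classical branch point}.

In Section \ref{sec:exp} we construct exact solutions, called \emph{models}, whose two sheets agree to order exactly $N$ along an analytic $(n-2)$-dimensional submanifold. A point is \emph{formally regular} if $u$ can be approximated there by models to every order (Definition \ref{def:fr}). Theorem \ref{main} follows from the next two results.

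\begin{thm}\label{thm:exp}
Let $u$ be a solution and $N\in\{2,\frac52,3,\dots\}$. Outside a set of dimension at most $n-3$, every point of frequency $N$ is formally regular.
\end{thm}

\begin{thm}\label{thm:uc}
Near a formally regular point of frequency $N$, the set $\K_u$ is an analytic $(n-2)$-dimensional submanifold and $|Dv|$ is comparable to $\operatorname{dist}(\cdot,\K_u)^{N-1}$.
\end{thm}

\begin{remark}\leavevmode
\begin{itemize}[leftmargin=2em]
\item[(a)] The bound $n-3$ is sharp. For $\K_u$, take $v=x_1x_2x_3$. Branch sets which are not manifolds along an $(n-3)$-dimensional set are constructed in \cite{TW} for harmonic functions and in \cite{FMM} for minimal graphs.
\item[(b)] Earlier regularity theorems for branch sets assume that the frequency is minimal, or that the points of high frequency have no gaps. See \cite{Kru,KW21}, and see \cite{KW26} and \cite{LPZ} for area minimising currents and $\Z_2$-harmonic spinors. Theorem \ref{thm:uc} deduces the absence of gaps from information at one point.
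\item[(c)] The proof uses the analyticity of the ambient metric. For smooth metrics, compare the Cantor-type examples of \cite{CH}.
\item[(d)] We do not treat multiplicities $Q\geq3$. Nor do we treat two-valued Dirichlet minimisers, the third class in \cite{Kru}. For these the Liouville property used in Section \ref{sec:comp} fails, as $\pm(z^{2N}-1)^{1/2}$ shows.
\end{itemize}
\end{remark}

Theorem \ref{thm:exp} is proved by a blow-up argument in the tradition of \cite{Sim,KW13}. Expansions of high order outside a small set were obtained for the obstacle problem in \cite{FS,FZ}, and repeated comparison with exact minimal graphs appears in \cite{BDF}.

For Theorem \ref{thm:uc} we use a Newton iteration along complexified rays from the point. Each step raises the order of approximation by a fixed factor, and the losses in radius are summable. The unknown branching of $u$ is confined to a thin tube, where it acts as a source for the linearised equation. If the error has size $e^{-L}$, this source is smaller than the error only by a factor $1/L$, because a neck joining the sheets can carry flux. So we need a linear estimate which loses less than $L$, and this is Proposition \ref{lin}. Its proof combines three classical tools: complex dilation \cite{AC}, almost analytic extension \cite{Dyn}, and a Carleman estimate of the type found in \cite{AN}.

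\subsection{Applications to Stable Minimal Hypersurfaces}
Let $\operatorname{sing}_\star V$ denote the set of points of the support of a varifold $V$ near which $V$ is not smoothly immersed.

\begin{cor}\label{cor:stable}
Let $V$ be a varifold limit in $B_2^{n+1}(0)$ of two-sided, properly immersed, stable minimal hypersurfaces with uniformly bounded area and with singular sets of finite $\Ha^{n-2}$ measure. Outside a relatively closed set of dimension at most $n-3$, the set $\operatorname{sing}_\star V\cap\{\Theta_V<3\}$ is an analytic $(n-2)$-dimensional submanifold consisting of classical branch points.
\end{cor}

A structural hypothesis can replace the assumption on the size of the singular set.

\begin{cor}\label{cor:stable2}
Let $V$ be a stationary integral $n$-varifold in $B_1^{n+1}(0)$ with no points of density $3/2$, such that every two-sided portion of its regular part is stable. Outside a relatively closed subset of $\{\Theta_V<3\}$ of dimension at most $n-3$, every point of $\operatorname{sing}_\star V\cap\{\Theta_V<3\}$ is either a classical branch point or a junction of five sheets along an $(n-1)$-dimensional submanifold.
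\end{cor}

Section \ref{sec:top} gives an application to the thin obstacle problem for minimal surfaces.

\subsection{Preliminaries}
Put $\iota=1$ in the minimal case and $\iota=0$ in the harmonic case, and give $\R^n\times\R^k$ the bilinear form $|dx|^2+\iota|du|^2$. Off $\K_u$, each sheet of a solution satisfies
\[\M(u):=g^{ij}(Du)D_{ij}u=0,\qquad g(P):=I+\iota P^TP,\]
and $g^{ij}(Du)D_{ij}$ is the Laplace--Beltrami operator of that sheet. Almgren's distance $\G$ between two unordered pairs is comparable to their Hausdorff distance. We say that $u$ is \emph{normalised} if $u(0)=2\mb0$ and $Du(0)=2\mb0$. This can be arranged at any point of $\K_u$ by a rigid motion, or for $\iota=0$ by translating and subtracting an affine function.

We use the following results. In the harmonic case they apply because of \cite[Theorem 1.2]{Sta}.
\begin{itemize}[leftmargin=3em]
\item[(F1)] \cite{SW} Solutions are $C^{1,1/2}$. If $\|Du\|_{C^{0,1/2}(B_1)}$ is small, then $\|v\|_{C^{1,1/4}(B_{1/2})}\leq C\sup_{B_1}|v|$. If these norms of $Du$ tend to zero along a sequence, then limits of multiples of $\pm v$ are harmonic.
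\item[(F2)] \cite{SW,KW21} The frequency function of $v$ at $x\in\K_u$, computed over the tangent plane, is monotone up to errors which vanish with the radius, locally uniformly in $x$. Its limit $\mathcal N(x)\geq3/2$ is upper semicontinuous. We use the following standard consequences.

If $u$ is normalised, $x_j\to0$, $\mathcal N(x_j)=\mathcal N(0)=N$ and $\rho_j\to0$, then a subsequence of $\pm v(x_j+\rho_j\cdot)$, normalised in $L^2(B_1)$, converges locally uniformly on $\R^n$ to a non-zero harmonic function which is homogeneous of degree $N$. The points about which this limit is homogeneous of degree $N$ form a subspace along which it is invariant. That subspace has dimension at most $n-2$, with equality if $N=3/2$. When equality holds, $2N\in\Z$ and the limit is a rotation of $\pm\Re(c(x_1+ix_2)^N)$ with $c\in\C^k$. Finally, $\dim_\Ha\{2\mathcal N\notin\Z\}\leq n-3$.
\item[(F3)] \cite{Kru} If $\mathcal N$ equals a constant in $\Z+\frac12$ on $\B_u$ near $x_0\in\B_u$, then $\B_u$ is an analytic $(n-2)$-dimensional submanifold near $x_0$.
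\end{itemize}

Fix $N\in\{2,\frac52,3,\dots\}$ and write $x=(z,y)\in\C\times\R^{n-2}$. Let
\[\Theta:=\{(e^{i\theta},\beta)\in S^1\times S^1:\beta^2=e^{2iN\theta}\}.\]
This is a double cover of the circle, and it is connected exactly when $N\notin\Z$. Given an \emph{axis} $\Gamma=\{z=\gamma(y)\}$, write $z-\gamma(y)=re^{i\theta}$. Then $\Theta$ defines a double cover of the complement of $\Gamma$, which we call \emph{the cover}, and on it $(z-\gamma)^N:=r^N\beta$. A function $m$ on the cover is also regarded as a two-valued function. Its even and odd parts under $\beta\mapsto-\beta$ are $m^e$ and $m^o$. We write $\lesssim$ for an inequality up to a constant factor.

\section{A Comparison Estimate Near the Axis}\label{sec:comp}

We show that the distance from a solution to an approximate model cannot concentrate near the axis.

\begin{defn}
A $C^2$ function $m$ on the cover of $B_1\setminus\Gamma$ is \emph{$(\eps,\mu,E)$-admissible} if $m^o\to0$ at $\Gamma$ and, for some $\phi=\Re(c(z-\gamma)^N)$ with $c\in\C^k$ and $|c|=\mu>0$,
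\begin{equation}\label{adm}
\begin{gathered}
\|\gamma\|_{C^2}+\mu+|Dm|+r^{1/2}|D^2m|\leq\eps,\qquad|\M(m)|\leq Er^{-1/2},\\
|Dm^o-D\phi|\leq\eps\mu\bigl(r+(E/\mu)^{1/N}\bigr)^{N-1}.
\end{gathered}
\end{equation}
\end{defn}

\begin{lem}\label{inner}
Consider a sequence, with the index suppressed, along which $\eps\to0$. Suppose that $u$ is a solution with $\|Du\|_{C^{0,1/2}(B_1)}\leq\eps$, that $m$ is $(\eps,\mu,E)$-admissible, and that $\G(u,m)\leq S$ in $B_1$, where $S>0$ and $E\leq S\leq\eps\mu$. Put $\rho:=(S/\mu)^{1/N}$.
\begin{itemize}[leftmargin=2em]
\item[(a)] For each $\kappa>0$, eventually $u$ lifts to a smooth function on the cover of $B_{7/8}\cap\{r\geq\kappa\rho\}$ with $|Du^o-D\phi|=o(\mu r^{N-1})$. There $w:=u-m$ satisfies $|w|+r|Dw|\leq CS$, with $C$ independent of $\kappa$.
\item[(b)] If $E=o(S)$, then a subsequence of $w/S$ converges locally uniformly to a bounded harmonic function $h$ on the cover of $B_{7/8}\setminus\{z=0\}$, called a \emph{blow-up}. If $h^e=0$, then
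\[\limsup S^{-1}\sup_{B_\sigma}\G(u,m)\leq C\sup_{B_{2\sigma}}|h|\qquad\text{for all }\sigma\leq1/4.\]
\end{itemize}
\end{lem}

\begin{proof}
We may assume that $c/\mu\to\hat c$, and we put $\hat\phi:=\Re(\hat cz^N)$. Integrating \eqref{adm} from $\Gamma$ gives $|m^o-\phi|\lesssim\eps\mu(r+\rho)^N$.

\emph{Step 1: the region $r\geq K\rho$, for a large constant $K$.} Here $\G(\pm v,\pm\phi)\lesssim(\eps+K^{-N})\mu r^N$. By (F1) and compactness, $Dv$ is within a small multiple of $\mu r^{N-1}$ of $\pm D\phi$. Since $|D\phi|$ is comparable to $\mu r^{N-1}$, the region misses $\K_u$, and the nearer sign defines the lift.

We have $|w^e|\leq S$ and $\min\{|w^o|,|u^o+m^o|\}\leq S$. From each point there is a segment of length comparable to $r$ along which $u^o+m^o$ has a nearly constant derivative of size comparable to $\mu r^{N-1}$. So within distance $CS/(\mu r^{N-1})$ there is a point at which $|u^o+m^o|>S$, and hence $|w^o|\leq S$. As $|Dw^o|\leq\mu r^{N-1}$, we get $|w|\leq CS$.

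\emph{Step 2: a Liouville property.} Let $\pm v_\infty$ be an entire two-valued $C^1$ harmonic function at bounded distance from $\pm\hat\phi$. We claim that $v_\infty=\hat\phi+b$ for a constant $b$, with $b=0$ unless $N\in\Z$.

By the argument of Step 1, for large $|z|$ the function $v_\infty$ lifts to the cover and $v_\infty-\hat\phi$ is bounded and harmonic. The function $|D_yv_\infty|$ is continuous, vanishes on the critical set and is subharmonic off it, so it is subharmonic. It is bounded by (F1), and it is $O(1/|z|)$. Averaging over large balls shows that it vanishes. Thus $v_\infty$ depends only on $z$.

For the same reasons, $F:=Nv_\infty-r\partial_rv_\infty$ has bounded and subharmonic modulus on $\C$, so $|F|$ is constant. If $F=0$, then $v_\infty$ is homogeneous and equals $\hat\phi$. Otherwise the critical set is empty, so $v_\infty$ is a single-valued harmonic function, $N\in\Z$, and $v_\infty-\hat\phi$ is constant.

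\emph{Step 3: proof of (a).} Take points at which $r\geq\kappa\rho$. If $r/\rho\to\infty$, Step 1 gives the assertion about $Du^o$. Otherwise rescale by $\rho$ about the point of $\Gamma$ with the same $y$, and divide $v$ by $S$. By (F1) and Step 2, a subsequence converges locally in $C^1$ to $\pm(\hat\phi+b)$ with $|b|\leq C$. This gives the lift and the bound on $|w|$. Wherever the lift is defined,
\begin{equation}\label{weq}
|g^{ij}(Du)D_{ij}w|\lesssim(\eps|Dw|+E)r^{-1/2},
\end{equation}
and interior estimates give $r|Dw|\leq CS$.

\emph{Step 4: proof of (b).} The convergence follows from (a) and \eqref{weq}. Write the equation as $\operatorname{div}A(Du)=0$. Its sum over the two sheets holds weakly in $B_1$. The same sum for $m$ is $O(Er^{-1/2})$, which by radial integration is the divergence of a field of size $O(E)$. Since $A(P+P')+A(P-P')$ is even in $P'$, subtraction gives
\[\operatorname{div}\bigl((I+O(\eps))Dw^e\bigr)=\operatorname{div}F_1,\qquad|F_1|\lesssim\mu S+E,\]
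where $w^e=u_a-m^e$. Here we used $(|Dv|+|Dm^o|)|Dw^o|\lesssim\mu r^{N-2}S$ for $r\geq\rho$, and $|Dv|^2+|Dm^o|^2\lesssim\mu\rho^{N-2}S$ for $r\leq\rho$. By the $W^{1,p}$ estimate with $p>n$, $w^e/S\to h^e$ uniformly in $B_{3/4}$.

Suppose $h^e=0$. Fix $\eta>0$ and take $\kappa^N$ much smaller than $\eta$. On $\{r\leq4\kappa\rho\}$, eventually $|m^o|+|w^e|\leq\eta S/10$, and by Step 3 $v$ is within $\eta S/10$ of $\pm v(\gamma(y),y)$. If $|v(\gamma(y),y)|>\eta S/2$, then Step 3 shows that $N\in\Z$ and that the lift and the bounds in (a) extend to the whole slice over $y$. If $|v(\gamma(y),y)|<3\eta S/5$, then $|w|\leq4\eta S/5$ wherever $w$ is defined in that slice with $r\leq4\kappa\rho$.

The right side of \eqref{weq} is $o(S)r^{-3/2}$, while $g^{ij}(Du)D_{ij}r^{1/2}\geq r^{-3/2}/8$. So for a suitable coefficient $o(S)$, the function
\[Z:=\bigl(|w|+o(S)r^{1/2}-\eta S\bigr)_+,\]
extended by zero where $w$ is undefined, is a bounded subsolution on the cover of a uniformly elliptic equation in divergence form. The axis has zero capacity and the Sobolev inequality holds on the cover. Moser's iteration therefore bounds $\sup_{B_\sigma}Z$ by a constant times the quadratic mean of $Z$ over $B_{2\sigma}$. Pass to the limit, and then let $\eta\to0$.
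\end{proof}

Where $\hat\phi\neq0$, the matching given by the lift is eventually the optimal one, so $\G(u,m)/S$ converges there to $(2|h^e|^2+2|h^o|^2)^{1/2}$. Arguing by contradiction, we obtain the following.

\begin{cor}\label{innercor}
For each $\eta>0$ there are $\eps,C>0$ with the following property. If $u$ is a solution with $\|Du\|_{C^{0,1/2}(B_1)}\leq\eps$, $m$ is $(\eps,\mu,E)$-admissible and $E+\sup_{B_1}\G(u,m)\leq\eps\mu$, then
\[\sup_{B_{1/4}}\G(u,m)\leq\eta\sup_{B_1}\G(u,m)+C\|\G(u,m)\|_{L^2(B_1\cap\{r>\eps\})}+CE.\]
\end{cor}

\section{Expansions to Infinite Order}\label{sec:exp}

\subsection{Models}
A \emph{triple} $(a,\gamma,f)$ consists of bounded holomorphic functions on polydiscs of a large fixed radius $R$. Here $a(x)\in\C^k$ is real for real $x$ and solves $\M(a)=0$, $\gamma(y)\in\C$, and $f(z,y)\in\C^k$ has $c:=f(0)\neq0$. The \emph{amplitude} of the triple is $\mu:=|c|$ and its \emph{size} is $\mu+\sup(|Da|+|\gamma|+|f-c|/\mu)$.

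By separation of variables, a bounded odd harmonic function on the cover of a ball with axis $\{z=0\}$ is a sum of homogeneous terms with degrees in $N+\Z$. It has the form $\Re\sum_\nu z^\nu c_\nu(|z|^2,y)$, where $\nu\geq0$ ranges over $N+\Z$ and $c_0$ is real. It is determined by its \emph{Goursat data} $\sum_\nu z^\nu c_\nu(y)$, where $c_\nu(y):=c_\nu(0,y)$. The coefficients of a term of degree $j$ are at most $C^j$ times its supremum on the unit sphere, so the Goursat data converge, with bounds, on a polydisc of fixed radius.

\begin{lem}\label{models}
Each triple of sufficiently small size $\eps$ determines a \emph{model} $m=m[a,\gamma,f]$ with axis $\{z=\gamma(y)\}$ and the following properties.
\begin{itemize}[leftmargin=2em]
\item[(a)] It is $(C\eps,\mu,0)$-admissible. The construction commutes with translations, and $m(\vt\cdot)/\vt$ has the triple $(a(\vt\cdot)/\vt,\gamma(\vt\cdot)/\vt,\vt^{N-1}f(\vt\cdot))$.
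\item[(b)] Its graph has a parametrisation $(\Psi,a\circ\Psi+V)$ by convergent power series in $z^{1/2},\bar z^{1/2},y$, with no terms of degree one in $z^{1/2}$ or in $\bar z^{1/2}$. This is conformal in $z$ modulo the $y$-directions. The map $\Psi$ is $C^1$-close to the identity, $\Psi(0,y)=(\gamma(y),y)$, and $V=O(|z|^N)$. If $N\in\Z$, only integer powers occur.
\item[(c)] Suppose that along a sequence $\eps\to0$, $c/\mu\to\hat c$ and $S=o(\mu)$. Let $m'$ belong to a triple
\[\bigl(a+S\dot a+o(S),\ \gamma+S\dot\gamma/\mu+o(S/\mu),\ f+S\dot f\bigr).\]
Then $\G(m',m)=O(S)$, and $(m'-m)/S\to\dot a+h_{\dot\gamma}+h_{\dot f}$ off the axis. The functions $h_{\dot\gamma}$ and $h_{\dot f}$ are odd, harmonic and linear in their data. The first is $-\Re(N\hat c\dot\gamma z^{N-1})+O(|z|^N)$, and the second has Goursat data $z^N\dot f$.
\end{itemize}
\end{lem}

The proof is in Appendix \ref{app}. Note that rescaling by $\vt<1$ does not increase the size if $\gamma(0)=0$.

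\begin{defn}\label{def:fr}
Let $u$ be normalised and $\mathcal N(0)=N$. The origin is \emph{formally regular} if for every $q$ there is a rescaled and rotated model $m_q$, with axis through $0$, such that $\G(u,m_q)=O(|x|^q)$ as $x\to0$.
\end{defn}

\subsection{Blow-ups at Points of Frequency $N$}
Let $u$ be normalised, with $0\in\K^N:=\{\mathcal N=N\}$. A \emph{configuration of size at most $\eps$} is a pair $(\tilde u,m)$ of the following kind. The function $\tilde u$ is a rotation of $u(x+\rho\cdot)/\rho$, where $x\in\K^N$ and $|x|+\rho\leq\eps$. The model $m$ has size at most $\eps$ and $\gamma(0)=0$. The \emph{relative error} $S/\mu$ is at most $\eps$, where $S:=\sup_{B_1}\G(\tilde u,m)$.

A sequence of configurations with sizes tending to zero and $S>0$ has a blow-up $h$. The even part $h^e$ extends harmonically across the axis. By the Cauchy--Kovalevskaya theorem, there are solutions
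\begin{equation}\label{even}
a'=a+Sh^e+o(S)
\end{equation}
of $\M(a')=0$ on a polydisc of fixed radius.

\begin{lem}\label{decay}
Every such blow-up satisfies $h^o=O(|x|^N)$.
\end{lem}

\begin{proof}
Fix a large $K$ and then a small $\vt$. To \emph{refit} a configuration, consider the solutions $a'$ within $KS$ of $a$ in $C^1$ on the polydisc of radius $\vt R$. Choose one which minimises $\sup_{B_\vt}\G(\tilde u,m[a',\gamma,f])$ up to a factor two, and rescale by $\vt$. Repeating this gives models $m_i$. In the original scale, put
\[S_i:=\sup_{B_{\vt^i}}\G(\tilde u,m_i),\qquad D_i:=\sup_{B_{\vt^i}}\G(\pm\tilde v,m_i^o)\leq S_i,\qquad e_i:=S_i/(\mu\vt^{Ni}).\]
We first claim that there is $\eps_*>0$ such that, for configurations of size at most $\eps_*$,
\begin{equation}\label{three}
S_1\geq\vt^{N-1/2}S_0\quad\Longrightarrow\quad D_2\geq\vt^{N-1/2}S_1.
\end{equation}
Blow up a sequence satisfying the hypothesis, and write $h^o=p+O(|x|^N)$, where $p$ is the sum of the terms of degree at most $N-1$. Put $|p|_\sigma:=\sup_{B_\sigma}|p|$. The competitor \eqref{even} and Lemma \ref{inner}(b) give $\limsup S_1/S_0\lesssim|p|_\vt+\vt^N$. Hence $|p|_\vt\gtrsim\vt^{N-1/2}$. By Lemma \ref{models}(c), refitting does not change the odd part of the blow-up. So
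\[\liminf D_2/S_0\geq|p|_{\vt^2}-C\vt^{2N}\gtrsim\vt^{N-1}|p|_\vt\gtrsim\vt^{N-1}\limsup S_1/S_0.\]
The constants do not depend on $\vt$, and \eqref{three} follows.

Next we claim that $S_1\leq\vt^{N-1/2}S_0$ if the size is small enough. Take a sequence for which this fails. By \eqref{three}, the $e_i$ increase by factors between $\vt^{-1/2}$ and $2\vt^{-N}$ up to an index with $e_i\leq\eps_*<e_{i+1}$. The total change in $Da$ is $O(\mu)$, so the sizes of the models still tend to zero. Also \eqref{three} gives $D_{i+2}\geq\vt^{N-1/2}S_{i+1}$. Rescale by $\vt^i$ and divide by $\mu\vt^{Ni}$. The odd parts of the models converge to $\hat\phi$, and by (F2) $\pm\tilde v$ subconverges to a function homogeneous of degree $N$. Thus $D_{i+2}=\vt^ND_{i+1}+o(\mu\vt^{Ni})$, which is a contradiction.

Iterating the second claim gives $h^o=O(|x|^{N-1/2})$, so $p=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:exp}}
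Fix $s\in(n-3,n-2)$, and let $\vt$ be the reciprocal of a large integer. Call a scale $\rho$ \emph{thick} at $x$ if $\Ha^s_\infty(\K^N\cap B_{\vt\rho}(x))\geq c_0\rho^s$, where $c_0=c_0(n,\vt)>0$ is small.

\begin{lem}\label{thick}
For all $x\in\K^N$ outside a set of dimension at most $s$, the integers $j$ for which $\vt^j$ is thick at $x$ have positive lower density.
\end{lem}

\begin{proof}
Use nested grids of cubes, with side $\vt^{j+1}/n$ in generation $j$. Let $\nu(Q)$ be the infimum of $\sum(\text{side})^s$ over coverings of $\K^N\cap Q$ by such cubes. Call $Q$ full if $\nu(Q)=(\text{side }Q)^s$. A full cube gives a thick scale at each of its points. The sum of $\nu$ over the children of $Q$ equals $\nu(Q)$ if $Q$ is not full, and is at most $\vt^{-n}\nu(Q)$ in any case. So the cubes of generation $j$ with at most $\kappa j$ full ancestors have $\sum\nu(Q)\leq C\vt^{-n\kappa j}$. The part of $\K^N$ in these cubes thus has $(s+2n\kappa)$-dimensional content at most $C\vt^{n\kappa j}$. This is summable in $j$, and $\kappa>0$ is arbitrary.
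\end{proof}

\begin{lem}\label{improve}
For each $\eta>0$ there is $\eps>0$ with the following property. Suppose that a configuration centred at $0$, at a thick scale $\rho$, has size at most $\eps$ and relative error $e$. Then one can change $a$, $\gamma$ and $f/\mu$ by at most $Ce$ in $C^1$, on the polydisc of radius $\vt R$, to obtain a configuration at scale $\vt\rho$ with relative error at most $\eta e$.
\end{lem}

\begin{proof}
Take a sequence of such configurations with sizes tending to zero, with blow-up $h$ and Goursat coefficients $c_\nu$. The closures of the rescaled sets $\K^N\cap B_{\vt\rho}$ subconverge to a compact set $Y$ with $\Ha^s_\infty(Y)>0$. By Lemma \ref{inner}(a), $Y\subset\{z=0\}$.

Let $(z_j,y_j)$ be rescaled points of $\K^N$ converging to $(0,y)\in Y$, and put $\delta_j:=z_j-\gamma(y_j)\to0$. Replace $\gamma$ by $\gamma+\delta_j$ and recentre at $(z_j,y_j)$. After rescaling by $1/2$, we obtain configurations with errors $O(S')$, where $S':=S+\mu|\delta_j|$. By Lemma \ref{models}(c), the odd part of the difference divided by $S'$ subconverges to
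\[\alpha h^o+\Re(N\hat c\hat\delta z^{N-1})+O(|z|^N),\qquad\alpha+|\hat\delta|=1.\]
By Lemma \ref{decay}, this vanishes to order $N$ at $(0,y)$. Hence $\alpha\neq0$, $c_\nu(y)=0$ for $\nu<N-1$, and $c_{N-1}(y)\in\C\hat c$.

A non-zero analytic function on a ball in $\R^{n-2}$ cannot vanish on a set of positive $\Ha^s$ measure. So these relations hold identically. Write $c_{N-1}=-N\hat c\dot\gamma$, and note that $\dot\gamma(0)=0$ by Lemma \ref{decay}. Then $h^o=h_{\dot\gamma}+h_{\dot f}$ for some $\dot f$, on a ball of fixed radius. Change the triple as in \eqref{even} and Lemma \ref{models}(c). The new blow-up is zero, so by Lemma \ref{inner}(b) the new error on $B_\vt$ is $o(S)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
Since $s>n-3$ is arbitrary, it suffices to show that $0$ is formally regular if its thick scales have positive lower density.

Small thick scales carry configurations of arbitrarily small size. Indeed, by (F2) a tangent map along thick scales is homogeneous about every point of a set of positive $\Ha^s$ measure, so it is a rotation of $\pm\Re(cz^N)$. Take $\gamma=0$ and $f$ constant, and let $a$ be the small solution of $\M(a)=0$ which equals $\tilde u_a$ on a large sphere. The averaged equation in Step 4 of Lemma \ref{inner} gives $\tilde u_a-a=O(\mu^2)$, and interior analyticity gives the required holomorphic bounds on $a$.

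Fix $q\geq3$. Put $l_i:=\log\eta$ if $\vt^i$ is thick, and $l_i:=-N\log\vt$ otherwise. If $\eta$ is small, then $\sum_{i<j}(l_i-q\log\vt)\to-\infty$. So there are arbitrarily large $j_0$ such that $\sum_{j_0\leq i<j}(l_i-q\log\vt)\leq0$ for all $j>j_0$. Each such scale $\vt^{j_0}$ is thick. Start there, apply Lemma \ref{improve} at thick scales, and simply rescale at the others. The relative errors satisfy $e_j\leq\vt^{q(j-j_0)}e_{j_0}$. They are summable, so the sizes remain small and the process continues indefinitely.

In the original coordinates, step $j$ changes the triple by $O(\vt^{qj})$ on a polydisc of radius comparable to $\vt^j$. Hence the Taylor polynomials of degree $q-2$ of the triples converge, and the $j$th triple differs from the limit by $O(\vt^{(q-1)j})$ on its polydisc. Completing the limiting jet of $a$ to a solution by the Cauchy--Kovalevskaya theorem, we obtain a model $m$ with $\G(u,m)=O(|x|^{q-1})$.
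\end{proof}

\section{A Taylor Remainder Estimate}\label{sec:lin}

Let
\[\Sp:=\{(\varrho,(e^{i\theta},\beta),y)\in[0,1]\times\Theta\times\R^{n-2}:\varrho^4+|y|^2=1\}.\]
This compact manifold with boundary maps to $S^{n-1}$ by $\omega=(z,y)$, where $z=\varrho^2e^{i\theta}$. From now on $r:=\varrho^2$. Gradients and integrals refer to the round metric, and $C^M$ norms refer to the smooth structure of $\Sp$. Put $\sH:=W^{1,2}(\Sp;\C^k)$, and let $\fa_0$ be the bilinear form of $-\Delta+(n-2)^2/4$ on $\sH$. It is coercive, and the eigenvalues of $4\fa_0$ are squares of integers.

Fix $\delta:=1/(10N)$ and $\delta_1:=\delta/100$. Then choose $\kappa>0$ small in terms of $\delta_1$, and $\eps>0$ small in terms of $\kappa$. Write
\[T:=e^{-s},\qquad p:=2+\kappa T,\qquad\Phi(s):=s+\delta_1(T-1),\qquad\zeta:=e^{-\Phi}.\]
The function $\zeta$ is a univalent coordinate on $\{|T|\leq1\}$, and for real $s_0\geq0$ the disc $\{|\zeta|\leq\zeta(s_0)\}$ lies in $\{|T|\leq e^{-s_0}\}$. Consider
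\begin{equation}\label{P}
P:=B^t\widetilde PB,\qquad\widetilde P:=-\partial_s\alpha\partial_s+\fa.
\end{equation}
Here $\alpha(T)\in L^\infty(\Sp)$ is scalar, $\fa(T)$ is a bounded symmetric bilinear form on $\sH$, and $B(T)$ is a matrix multiplier on both $L^2(\Sp)$ and $\sH$. We assume that they are holomorphic near the closed unit disc and real for real $T$. We also assume that they are within $\eps$ of $1/p$, $p\fa_0$ and $I$ in the $C^1$ norm of the disc, with equality at $T=0$.

For a large $\tau\in\Z+\frac12$ and $s_0\geq0$, put
\[\psi:=\tau(\Phi-\Phi(s_0)),\qquad\varpi(s):=\min\{\tau,\tau^{3/4}e^{s/4}\}.\]
On the cylinder $(s_0,\infty)\times\Sp$ let $\|V\|_1:=\tau\|V\|_{L^2}+\|\nabla V\|_{L^2}$, where $\nabla$ includes $\partial_s$. Let $\|\cdot\|_{-1}$ be the dual norm on $W^{-1,2}$.

\begin{prop}\label{lin}
Let $h$ be an $\sH$-valued polynomial in $\zeta$ of degree less than $\tau$. Suppose that $G$ and $e:=Ph-G$ are holomorphic in $T$ with values in $L^2(\Sp)$, that $h$ and $G$ vanish at $T=0$, and that $e=O(T^\tau)$. Let $w\in W_0^{1,2}((s_0,\infty)\times\Sp)$ satisfy $\|e^\psi(w-h)\|_1<\infty$, and put
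\[\fF:=\|e^\psi(Pw-G)\|_{-1}+\sup_{|T|\leq e^{-s_0}}\|G\|_{L^2(\Sp)}.\]
Then, with $C$ independent of $\tau$ and $s_0$:
\begin{itemize}[leftmargin=2.5em]
\item[(i)] $\|\varpi^{-1}e^\psi(w-h)\|_1\leq C\fF$;
\item[(ii)] $\|h\|_\sH\leq\tau^C\fF$ for $|\zeta|\leq\zeta(s_0)$;
\item[(iii)] for $j\leq(1-\delta_1)\tau-1$, the coefficient of $T^j$ in $h$ has $\sH$-norm at most $\tau^Ce^{js_0}\fF$.
\end{itemize}
\end{prop}

We first show that a solution can be continued to the negative $T$-axis with no loss of radius.

\begin{lem}\label{rotate}
Let $\sigma\geq0$, and let $W\in W^{1,2}((\sigma,\infty)\times\Sp)$ solve $\widetilde PW=G$, with $G$ as above. Then $W$ extends holomorphically to $\{\Re s>\sigma,\,|\Im s|<\pi\}$, with weak boundary values on $\Im s=\pm\pi$ which solve the equation there. Moreover
\[\sup_{|\chi|\leq\pi}\|W(\cdot+i\chi)\|_{W^{1,2}}\lesssim\|W\|_{W^{1,2}}+\sup_{|T|\leq e^{-\sigma}}\|G\|_{L^2(\Sp)}.\]
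\end{lem}

\begin{proof}
By coercivity, $W$ is a limit of Galerkin solutions with values in complexified real finite-dimensional subspaces of $\sH$. It suffices to prove the estimate for these and take weak limits. A Galerkin solution solves an ordinary differential equation which has a regular singular point at $T=0$ with real non-zero exponents. So it extends to $\Re s\geq\sigma$ and decays exponentially on horizontal rays.

Let $0\leq\chi\leq\pi$. Pair the equation with $\overline W$ and integrate along the path from $\sigma$ to $\sigma+i\chi$ to $\infty+i\chi$. This gives
\[\Re\int\Bigl(\langle\alpha W_s,\overline{W_s}\rangle\,\overline{ds}+\fa[W,\overline W]\,ds-\langle G,\overline W\rangle\,ds\Bigr)=-\Re\langle\alpha W_s,\overline W\rangle(\sigma).\]
The right side does not depend on $\chi$. On the vertical segment $\Im T\leq0$, and the imaginary parts of $\alpha-1/p$ and $\fa-p\fa_0$ are $O(\eps|\Im T|)$. Since $\eps\ll\kappa$, we have $\Im\alpha\geq0$ and $\Im\fa[W,\overline W]\leq0$ there. So the quadratic terms on this segment are non-negative. On the horizontal ray they are coercive. The terms containing $G$ are at most $C\sup\|G\|\cdot\sup_\chi\|W(\cdot+i\chi)\|_{W^{1,2}}$, by the Schwarz lemma and the trace inequality. Comparison with $\chi=0$ gives the estimate. Negative $\chi$ is symmetric.
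\end{proof}

The two continuations need not agree on the negative axis, and we estimate their difference by a Carleman inequality. Let $P^-$ be $\widetilde P$ with its coefficients evaluated at $T=-e^{-s}$ for $s\geq0$, and at $T=-1$ for $s<0$.

\begin{lem}\label{carleman}
If $J\in W^{1,2}$ has compact support in $s\geq-1/2$, then $\|\varpi^{-1}e^\psi J\|_1\lesssim\|e^\psi P^-J\|_{-1}$, the norms being taken over $s>-1$.
\end{lem}

\begin{proof}
Put $P_\psi:=e^\psi P^-e^{-\psi}$. Its coefficients are real, so we may consider real functions. Suppose first that $V\in W^{1,2}$ vanishes near $s=-1$ and that $P_\psi V\in L^2$. Difference quotients in $s$ justify pairing $P_\psi V$ with $V_s$, and
\[\int\langle P_\psi V,V_s\rangle=\int(2\psi'\alpha-\tfrac12\alpha_s)|V_s|^2+\tfrac12(\psi'^2\alpha)_s|V|^2+(\alpha\psi')_sV\cdot V_s-\tfrac12\fa_s[V,V].\]
Here $\psi'$ is comparable to $\tau$, $\psi''=\delta_1\tau e^{-s}$, and $\alpha_s,\fa_s=O(\kappa e^{-s})$. Pairing with $e^{-s}V$ gives
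\[\int e^{-s}\|V\|_\sH^2\lesssim\tau^2\|e^{-s/2}V\|_{L^2}^2+\|V_s\|_{L^2}^2+\tau^{-2}\|P_\psi V\|_{L^2}^2.\]
As $\kappa\ll\delta_1$, these two relations imply $\|e^{-s/2}V\|_1\lesssim\tau^{-1/2}\|P_\psi V\|_{L^2}$.

Now let $V:=e^\psi J$ and $F:=\|P_\psi V\|_{-1}$. For a large constant $K$, the operator $P_\psi+K\tau^2$ is coercive for $\|\cdot\|_1$. Solve $(P_\psi+K\tau^2)V_1=P_\psi V$ in $W_0^{1,2}$, and cut $V_1$ off near $s=-1$. Then $\|V_1\|_1\lesssim F$ and $\|P_\psi(V-V_1)\|_{L^2}\lesssim\tau F$. Hence
\begin{equation}\label{carl1}
\|e^{-s/2}V\|_1\lesssim\tau^{1/2}F.
\end{equation}

The limit of $P_\psi$ as $s\to\infty$ is $-\frac12(\partial_s-\tau)^2+2\fa_0$. Its symbols are $\frac12((\xi+i\tau)^2+j^2)$ with $j\in\Z_{\geq0}$. Since $\tau\in\Z+\frac12$, their moduli are $\gtrsim(\tau+j+|\xi|)^2/\tau$. So the inverse of this operator has norm at most $C\tau$ from $\|\cdot\|_{-1}$ to $\|\cdot\|_1$. By perturbation, $P_\psi$ satisfies the same estimate for functions supported where $\tau e^{-s}$ is less than a small constant. Apply this to $V$ multiplied by a cut-off at unit scale. The commutator is supported where $e^{-s}$ is comparable to $1/\tau$, and by \eqref{carl1} its $\|\cdot\|_{-1}$ norm is $O(F)$. Together with \eqref{carl1}, this gives $\|V\|_1\lesssim\tau F$. Finally, $\varpi^{-1}\leq\tau^{-1}+\tau^{-1/2}e^{-s/2}$.
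\end{proof}

\begin{proof}[Proof of Proposition \ref{lin}]
\emph{Decomposition of the source.} Cut off $w-h$ near $s=l$, so that $w=h$ for $s\geq l$. We let $l\to\infty$ at the end. Then $Pw=G+f+e\mathbf 1_{s>l}$, where $f$ is supported in $s\leq l$ and $\|e^\psi f\|_{-1}\leq\fF+o(1)$. Moreover $e^{\psi(l)}\sup_{|T|\leq e^{-l}}\|e\|_{L^2(\Sp)}=o(1)$. We omit these $o(1)$ terms below.

Write $B^{-t}f=\partial_sF_0+F_1$, where $e^\psi F_0$ and $e^\psi F_1$ have bounded support and norm $O(\fF)$ in $L^2(L^2(\Sp))$ and $L^2(\sH^*)$ respectively. This is possible because a term $\tau F$ equals $-\partial_s(\tau\int_s^\infty F)$. Restrict $F_0$ and $F_1$ to the intervals $(\sigma_j-1/\tau,\sigma_j)$, where $\sigma_j:=s_0+j/\tau$. Let $W_j\in W_0^{1,2}$ solve the equation for $\widetilde P$ with the corresponding source. Add two further solutions, for the sources $B^{-t}G$ and $B^{-t}e\mathbf 1_{s>l}$, with $\sigma_j:=s_0$ and $\sigma_j:=l$. By coercivity,
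\[Bw=\sum_jW_j,\qquad\sum_je^{2\psi(\sigma_j)}\|W_j\|_{W^{1,2}}^2\lesssim\fF^2.\]
The sum is finite. Lemma \ref{rotate} extends $W_j$ to $\Re s>\sigma_j$, and the same bound holds on each line $\Im s=\chi$. We will use the following consequence of the Cauchy--Schwarz inequality: if $U_j$ is supported in $s\leq\sigma_j+1/\tau$, then
\begin{equation}\label{schur}
\Bigl\|e^\psi\sum_j|U_j|\Bigr\|_{L^2}^2\lesssim\sum_je^{2\psi(\sigma_j)}\|U_j\|_{L^2}^2.
\end{equation}

\emph{An almost analytic extension.} For a function $w'$, let $\mathcal V(w'):=(\partial_\Phi w',w')$, with values in $L^2(\Sp)\times\sH$. Let $\chi_j$ increase from $0$ to $1$ on $(\sigma_j,\sigma_j+1/\tau)$ with $|\chi_j'|\lesssim\tau$, and put
\[\mathbf V(s):=\sum_j\chi_j(\Re s)\,\mathcal V(B^{-1}W_j)(s),\qquad|\Im s|<\pi.\]
By \eqref{schur}, $\|e^\psi(\mathbf V-\mathcal V(w))\|_{L^2}\lesssim\fF$ on the real axis. On each line $s=\sigma+i\chi$ we have
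\begin{equation}\label{dbar}
\|e^{\psi(\sigma)}\bar\partial\mathbf V\|_{L^2(d\sigma)}\lesssim\tau\fF.
\end{equation}
For large $\Re s$, analytic continuation gives $\sum_jW_j=Bh$ and $\mathbf V=\mathcal V(h)$.

The function $J_j:=W_j(\cdot+i\pi)-W_j(\cdot-i\pi)$ solves $P^-J_j=0$ for $s>\sigma_j$, because the holomorphic sources are single-valued. Extend it by reflection in $\sigma_j$, cut off at distance $1/2$. Then $J:=\sum_jJ_j$ has compact support. Since $P^-J_j$ is supported in $s\leq\sigma_j$, \eqref{schur} gives $\|e^\psi P^-J\|_{-1}\lesssim\fF$. By Lemma \ref{carleman} and \eqref{schur},
\begin{equation}\label{jump}
\bigl\|\varpi^{-1}e^{\psi(\sigma)}\bigl(\mathbf V(\sigma+i\pi)-\mathbf V(\sigma-i\pi)\bigr)\bigr\|_{L^2(d\sigma)}\lesssim\fF.
\end{equation}

\emph{The Cauchy formula.} Regard $\mathbf V$ as a compactly supported function of $\zeta\in\C$, with a jump along the negative axis. The function $\zeta^{-\tau-1/2}(\mathbf V-\mathcal V(h))$ vanishes near $0$ and at $\infty$, so it is the Cauchy transform of its $\bar\partial$-derivative. Thus, for real $s$, $e^\psi(\mathbf V-\mathcal V(h))(s)$ is a constant multiple of the integral of $e^{\psi(s')}\bar\partial\mathbf V(s')$, including the jump, against the kernel
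\[\frac{\Phi'(s')}{2\sinh\bigl(\frac12(\Phi(s')-\Phi(s))\bigr)}.\]
This kernel is $(s'-s)^{-1}+O(1)$ for $|s'-s|\leq1$, and is $O(e^{-|\Re s'-s|/2})$ otherwise. Since $\log\varpi$ is $\frac14$-Lipschitz, the kernel maps $L^2(\varpi^{-2}d\sigma)$ on each horizontal line to the same space on the real axis, with a uniform bound. Moreover
\[\tau\varpi(\sigma)^{-1}\bigl|e^{\psi(\sigma+i\chi)-\psi(\sigma)}\bigr|=\max\{1,(\tau e^{-\sigma})^{1/4}\}\,e^{-\delta_1\tau e^{-\sigma}(1-\cos\chi)}\lesssim|\chi|^{-1/2},\]
which is integrable in $\chi$. So \eqref{dbar} and \eqref{jump} give $\|\varpi^{-1}e^\psi\mathcal V(w-h)\|_{L^2}\lesssim\fF$. Integrating $\partial_s(w-h)$ from infinity bounds $\tau(w-h)$ in the same norm, and (i) follows.

The coefficient of $\zeta^j$ in $\mathcal V(h)$ is a constant multiple of $\int e^{j\Phi}\Phi'\bar\partial\mathbf V$, and that of $T^j$ is a constant multiple of $\int e^{js}\bar\partial\mathbf V$. Since $\Re\Phi(\sigma+i\chi)\leq\Phi(\sigma)$ and $\psi(\sigma)\geq(1-\delta_1)\tau(\sigma-s_0)$, (ii) and (iii) follow from \eqref{dbar} and \eqref{jump}.
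\end{proof}

\section{Proofs of the Main Theorems}\label{sec:proofs}

Until Section \ref{sec:end}, $u$ is normalised and $0$ is formally regular.

\subsection{Formal Charts}
Rotate so that the common leading odd term of the models $m_q$ is $\Re(cz^N)$. The odd part of a model vanishes to order $N$ on its axis, and has gradient comparable to the $(N-1)$th power of the distance to the axis. So the axes of $m_q$ and $m_{q'}$, for $q'>q$, agree to order $q/N$. They therefore define a formal axis $z=\hat\gamma(y)=O(|y|^2)$, and the models define a formal solution $\hat u$ in the variables $\sz:=z-\hat\gamma(y)$ and $y$.

After a linear change of parameters, the map $\Psi$ in Lemma \ref{models}(b) is the identity plus terms of higher homogeneity. Inverting it shows that $\hat u$ is a sum of terms $|\sz|^{i/2}y^J$, of homogeneity at least $2$, multiplied by trigonometric polynomials on $\Theta$ of degree at most $C(i+|J|)$. Moreover $\hat u$ is a single-valued power series plus terms with $i\geq2N$. If $N\in\Z$, each sheet of $\hat u$ is a power series.

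A \emph{polynomial} on $\Sp$ is a polynomial in $\varrho,y,e^{\pm i\theta},\beta^{\pm1}$. Fix a large integer $M$. We use the Markov inequality
\begin{equation}\label{markov}
\|F\|_{C^M(\Sp)}\leq C(1+\deg F)^C\|F\|_{L^2(\Sp)},
\end{equation}
which is proved in Appendix \ref{app}. If $N\notin\Z$, a polynomial is \emph{regular} if it has the form $F_0(y)+F_1(y)z+F_2(y)\bar z+O(\varrho^3)$. If $N\in\Z$, it is \emph{regular} if it is a polynomial in $(z,\bar z,y)$ on each sheet and is even on $\partial\Sp$. In both cases $|\nabla^jF|\lesssim(1+r^{3/2-j})\|F\|_{C^M}$ for $j\leq4$. A series $\sum F_jT^j$ has \emph{slope} at most $\Lambda$ if $\deg F_j\leq\Lambda j$ for all $j\geq1$.

For $\lambda>0$, define the coordinate $T=e^{-s}$ by
\[t=\lambda T^2e^{\kappa T}.\]
A \emph{chart} is a series $X=(\Psi,U)=t\,\Xi$ in $t^{1/2}$ with values in $\R^n\times\R^k$, such that $\Xi=(\omega,0)+O(T)$ has real regular coefficients. Its slope is that of $\Xi$. Let $g$ be its induced metric, and put $\sfb[X]:=t^{-2}\langle X_s,d_\omega X\rangle$. We call $X$ \emph{exact} if $\Psi$ maps $\partial\Sp$ into the formal axis and $U=\hat u\circ\Psi$. We call $X$ \emph{correct to order $d$} if it agrees with an exact chart modulo $tT^d$ and $\sfb[X]=O(T^d)$. These notions do not depend on $\lambda$.

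We extend functions from $\partial\Sp$ to $\Sp$ by harmonic extension in $y$. For a chart $X$, let $\eta$ be the extension of $(\hat\gamma(\Psi^y)-\Psi^z,0)|_{\partial\Sp}$, and put
\begin{equation}\label{formalw}
\widehat\Psi:=\Psi+\eta,\qquad\sw:=\hat u\circ\widehat\Psi-U-(D\hat u\circ\widehat\Psi)\eta.
\end{equation}

\begin{lem}\label{formal}
Let $X$ be correct to order $d$, with slope at most $\Lambda$, where $\Lambda\geq1$. Then $\eta/t$ and $\sw/t$ are $O(T^d)$, with regular coefficients and slope at most $C\Lambda$. There is a chart $X^+$ of slope at most $C\Lambda$ which is correct to order $2d$. Modulo $T^{2d}$, the series $(X^+-X)/t$ is obtained from $\eta/t$, $\sw/t$ and $\sfb[X]$ by a bounded number of linear operations. These are differentiation, integration in $s$, taking and extending Taylor coefficients in $\varrho$ at $\partial\Sp$, and multiplication by analytic expressions in $\Xi$ and its derivatives.
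\end{lem}

\begin{proof}
The $\sz$-coordinate of $\widehat\Psi$ is regular and vanishes on $\partial\Sp$. It therefore equals $tz(1+F)$, where $F=O(T)$ has polynomial coefficients. Substituting in $\hat u$ shows that $\hat u\circ\widehat\Psi/t$ and $D\hat u\circ\widehat\Psi$ have slope at most $C\Lambda$. They are regular because $N\geq2$. So the first assertion holds, and the chart
\[\widehat X:=(\widehat\Psi,\hat u\circ\widehat\Psi)=X+\bigl(\eta,\ \sw+(D\hat u\circ\widehat\Psi)\eta\bigr)\]
is exact. Modulo $T^d$, the factor $D\hat u\circ\widehat\Psi$ equals $dU(d\Psi)^{-1}$.

It remains to remove $\sfb:=\sfb[\widehat X]$. Let $\xi=\xi^s\partial_s+\xi^\omega=O(T^d)$ be a vector field with regular Cartesian components, whose $z$-component vanishes on $\partial\Sp$. Its formal flow preserves exact charts. Modulo $T^{2d}$, it adds $t^{-2}(g_{ss}\,d_\omega\xi^s+g_{\omega\omega}\,\partial_s\xi^\omega)$ to $\sfb$. First use a field tangent to $\{z=0\}$ to remove the restriction of $\sfb$ to that sphere. This requires one integration in $s$.

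Let $Y$ and $Y_1$ be the extensions of the boundary values of the new $\widehat X$ and $\widehat X_s$. Then
\[t^2\sfb=d_\omega\langle Y_1,\widehat X-Y\rangle-\langle d_\omega Y_1,\widehat X-Y\rangle+\langle Y_1,d_\omega Y\rangle+\langle\widehat X_s-Y_1,d_\omega\widehat X\rangle.\]
Modulo $t^2T^{2d}$, the last three terms have regular components which vanish on $\partial\Sp$. Write $\sfb(\partial_r)=b_0+b_1\varrho+b_2\varrho^2+O(\varrho^3)$, extend the $b_j$, and put $q:=b_0r+\frac23b_1r^{3/2}+\frac12b_2r^2$. Then $q-t^{-2}\langle Y_1,\widehat X-Y\rangle$ is a quadratic form in $z$ plus $O(r^{5/2})$. So $q$ and $\sfb-d_\omega q$ are regular and vanish on $\partial\Sp$. Put $\xi^s:=-t^2q/g_{ss}$. Then $t^2\sfb+g_{ss}\,d_\omega\xi^s$ is regular and vanishes on $\partial\Sp$. This property survives multiplication by $g_{\omega\omega}^{-1}$, whose boundary values are locally independent of $\theta$. One more integration in $s$ gives the required $\xi^\omega$.
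\end{proof}

\subsection{The Inductive Hypothesis}
The chart $(t\omega,0)$ is correct to order $1$. Fix a large exponent $A$, and then a large power $d_0$ of two. By Lemma \ref{formal}, there is a chart $X_0=t\,\Xi_0$ which is correct to order $d_0$ and has slope at most $d_0^A$, with $\Xi_0$ a polynomial in $t^{1/2}$ of degree less than $d_0$. Finally choose $\lambda_0>0$ small in terms of $X_0$ and $u$. Constants below do not depend on $d_0$ or $\lambda_0$.

Let $\|\cdot\|_\lambda$ be the $C^M$ norm on $\{|T|<1\}\times\Sp$, with derivatives taken in $(t/\lambda)^{1/2}$ and on $\Sp$. It does not increase when $\lambda$ decreases. If $\Xi$ is close to $(\omega,0)$ in this norm, then for real $T>0$ the map $\Psi$ is a double cover branched along an axis $\Gamma_X$, and $X$ parametrises the graph of a function $m_X$ on the cover.

\textbf{Hypothesis $(\star)_{d,\lambda}$:} We have $d\geq d_0$ and $\lambda\leq\lambda_0$, and there is a chart $X$, holomorphic in $|T|<1$, with the following properties.
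\begin{itemize}[leftmargin=2.5em]
\item[(i)] It is correct to order $d$, its slope is at most $d^A$, and all its coefficients have degree at most $d^{A+1}$.
\item[(ii)] $\|t^{-N}(\Xi-\Xi_0)\|_\lambda\leq1-1/d$.
\item[(iii)] Let $0<T\leq1-1/d$. Where $r\geq d^{-3}$, $u\circ\Psi$ has a smooth branch within $tT^d$ of $U$. Where $r\leq d^{-2}$, $\G(u,m_X)\circ\Psi\leq tT^d$.
\end{itemize}

Hypothesis $(\star)_{d_0,\lambda_0}$ holds with $X=X_0$. Indeed, for large $q$, $X_0$ is within $O(t^{1+d_0/2})$ of a parametrisation of the graph of $m_q$, and Lemma \ref{inner}(a) provides the branch.

We record some consequences of (i) and (ii). Since $\lambda_0$ is small, $\Xi$ is as close to $(\omega,0)$ as we wish. The function
\[\Delta[X]:=t^{-N}m_X^o\circ\Psi\]
is smooth near $\partial\Sp$. To see this, find the second preimage of $\Psi(s,\omega)$ by the implicit function theorem. If $N\in\Z$, do so in the variables $(s,z,y)$. If $N\notin\Z$, write the second preimage as $(s+\varrho^2s',\varrho(1+\varrho'),\theta+2\pi+\theta',y+\varrho^2y')$ and divide the equation by $\varrho^2$.

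This also shows that the Taylor coefficients $\Delta_j[X]$ in $\varrho$ at $\partial\Sp$ are $t^{1-N}$ times analytic expressions in the derivatives of $\Xi$ there. So they are holomorphic in $|T|<1$. By (i),
\begin{equation}\label{Delta}
\Delta_0=\Delta_1=0,\qquad\Delta_j=O(T^{d-2N})\quad\text{for }j<2N.
\end{equation}
We have $\Delta[X_0]=\Re(cz^N)+O(t^{1/2})$, and (ii) gives $\Delta[X]-\Delta[X_0]=O(t)$. So $\Delta[X]$ is as close as we wish to $\Re(cz^N)$ in $C^{2N+2}$ for real $T$. The same holds for the coefficients $\Delta_j$ with $j\leq2N$ for complex $T$.

\begin{prop}\label{step}
Hypothesis $(\star)_{d,\lambda_-}$ implies Hypothesis $(\star)_{d',\lambda}$, where
\[d':=\lceil(1+\delta/2)d\rceil,\qquad\lambda:=\lambda_-^{1+d^{-1/10}}.\]
The new chart $X'$ satisfies $\Xi'-\Xi=O(T^d)$ and $\|t^{-N}(\Xi'-\Xi)\|_\lambda\leq d^{-2}$.
\end{prop}

\subsection{Proof of Proposition \ref{step}}

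\emph{Step 1: linearisation.} Let $T_-$ and $T$ be the coordinates belonging to $\lambda_-$ and $\lambda$. At fixed $T$ we have $\partial\log T_-/\partial\log\lambda=1/(2+\kappa T_-)$, whose real part is at least $1/3$. Hence, for $|T|\leq1$,
\[|T_-|^d\leq\E:=\lambda_-^{d^{9/10}/3}|T|^d.\]
Put $L:=\log(1/\E)$ and $\tau:=\lceil(1+\delta)d\rceil+\frac12$. For real $s\geq0$ we have $L\gtrsim\tau^{9/10}+\tau s$. Considering $s\leq\frac12\log\tau$ and $s\geq\frac12\log\tau$ separately gives
\begin{equation}\label{gain}
\varpi/L\lesssim1/\log\tau.
\end{equation}
We write $O^*(\E)$ for a quantity bounded by $(d/|t|)^C\E$. As $d_0$ is large, each such quantity is at most $\E^{1-\delta_1}$.

Let $m:=m_X$. By the Schwarz lemma in $T_-$, the quantities $\sfb[X]$, $r^{1/2}\M(m)\circ\Psi$ and $\Delta_j$ for $j<2N$ are $O^*(\E)$, together with their first derivatives in $s$ and on $\Sp$. Rescale a ball of radius $t\ell$ centred on $\Gamma_X$ to unit size, where $d^{-C}\leq\ell\leq d^{-2}$. By \eqref{Delta} and Taylor's theorem, the rescaled $m$ satisfies
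\begin{equation}\label{odd}
|Dm^o-D\phi|\leq\tfrac12\eps\mu\,|z-\gamma(y)|^{N-1}+O^*(\E),\qquad\mu=|c|(t\ell)^{N-1}.
\end{equation}
So it is $(\eps,\mu,O^*(\E))$-admissible. By (iii) and Lemma \ref{inner}(a), the branch of $u\circ\Psi$ extends to $r\geq\E^{3\delta_1}$. Put
\[\sn:=\lambda^{-1}(t/\lambda)^{(n-2)/2},\qquad w:=\sn\,(u\circ\Psi-U).\]
Interior estimates give $r^j|\nabla^jw|=O^*(\E)$ there, for $j\leq2$.

Take the orthonormal normal frame of $X$ which is parallel along the $s$-lines and standard at $T=0$. Let $B$ send a vertical vector to its normal components in this frame. If $\iota=0$, take $B=I$ and omit the curvature terms below. Write the second variation form with the mixed terms $\sfb[X]$ deleted from the metric, and evaluate it on the normal field with components $W/\sn$. After an integration by parts in $s$, it becomes $\lambda^n\int(\langle\alpha W_s,W_s\rangle+\fa[W,W])\,ds$.

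The chart $(t\omega,0)$ has metric $t^2(p^2ds^2+d\omega^2)$, which gives $\alpha=1/p$ and $\fa=p\fa_0$. For $X$, the normal connection, the second fundamental form and $\nabla B$ are bounded by small multiples of $|T|r^{-1/2}$ in cylindrical coordinates. Multiplication by $r^{-3/4}$ is bounded from $\sH$ to $L^2(\Sp)$. So the resulting operator \eqref{P} satisfies the assumptions of Section \ref{sec:lin}.

The suitably normalised mean curvature of $X+(0,w'/\sn)$ has the form $Pw'-G+Q(w')$. Here $G$ is holomorphic and $r^{1/2}G=O^*(\E)$. Each term of $Q(w')$ is either at least quadratic in $w'$ and its derivatives, or is linear with a factor $\sfb[X]$ or $\M(m)$ or one of their derivatives. Thus
\begin{equation}\label{Pw}
|Pw-G|\leq\E^{3/2}\qquad\text{where }r\geq\E^{3\delta_1}.
\end{equation}

Let $h$ be the Taylor polynomial in $\zeta$, of degree less than $\tau$, of the formal series $\sn\sw$ from \eqref{formalw}. It is $O(T^d)$, and its coefficients are regular of degree at most $d^C$. Since $\hat u$ is a formal solution, $e:=Ph-G=O(T^{\tau+1/2})$. Put $R:=w-h$. Expanding $m_q\circ\Psi$ about $\widehat\Psi$ for large $q$ shows that $w$ has the expansion $\sn\sw$ up to $O(T^{2d-C})$ where $r\geq\E^{3\delta_1}$. Interpolating with the bound on $\nabla^2w$, we see that $R$ and $\nabla R$ are $O(T^{\tau+1/2})$ there as $T\to0$. This makes the weighted norms below finite.

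\emph{Step 2: a continuity argument.} For $s_0\geq0$ put
\[\E_0:=\E(s_0),\qquad\fd:=\E_0^{1-\delta/10},\qquad\fh:=\fd+\sup_{|\zeta|\leq\zeta(s_0)}\|h\|_\sH.\]
In Steps 3--5 we prove that
\begin{equation}\label{boot}
\fh\leq\E_0^{1-\delta/4}\quad\Longrightarrow\quad\fh\leq d^C\fd.
\end{equation}
The hypothesis holds for large $s_0$, and the conclusion is strictly stronger. So, by continuity, both hold for $s_0=0$.

Assume the hypothesis, and let $m_h$ be the function whose graph is $X+(0,h/\sn)$. By \eqref{markov}, $h$ is bounded by $d^C\fh$ in $C^M$ on $\{|\zeta|\leq\zeta(s_0)\}$. The functions $e$ and $\sn t^2\M(m_h)\circ\Psi$ are holomorphic there, are bounded by $d^C\fh r^{-1/2}$, and vanish to order $\tau+\frac12$. For real $s\geq s_0$, the Schwarz lemma gives
\begin{equation}\label{hbounds}
\|h\|_{C^M}\leq\E^{1-\delta/2},\qquad e^\psi r^{1/2}\bigl(|e|+|\sn t^2\M(m_h)|\bigr)\leq d^C\fh\,e^{-(s-s_0)/3}.
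\end{equation}

\emph{Step 3: the error near the axis.} Let $\ell:=d^{-A'}$, where $A'$ is a large constant fixed before $d_0$. The exponents $C$ in \eqref{hbounds}, in Proposition \ref{lin} and in
\[\fr:=\fd+\ell d^C\fh\]
do not depend on $A'$. Choose a maximal $\ell/100$-separated set of points $x_i$ in the axis $\{z=0,\,s>s_0+2\ell\}$ of the cylinder, with $s$-coordinates $s_i$. Let $B_i\subset\R^n$ be the ball of radius $t(s_i)\ell/4$ about $\Psi(x_i)$, and put
\[S_i:=e^{\psi(s_i)}\sn(s_i)\sup_{B_i}\G(u,m_h),\qquad E_i:=\fr\,e^{-(s_i-s_0)/3}.\]

After rescaling $4B_i$ to unit size, $m_h$ is admissible with
\[E=\ell^{1/2}d^C\fh\,e^{-\psi-(s-s_0)/3}/(\sn t)+\E^{1+2\delta},\]
evaluated at $s_i$. Indeed, the bound on $\M(m_h)$ is \eqref{hbounds}, and $m_h^o=0$ on the axis because $h$ is regular. Also \eqref{odd} holds for $m_h$ with additive error $\E^{1-\delta}$. This error is at most $\frac12\eps\mu^{1/N}E^{1-1/N}$, because $(1+2\delta)(1-1/N)\leq1-8\delta$. In the units of $S_i$, the quantity $E$ is $O(E_i)$.

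Apply Corollary \ref{innercor} on $4B_i$. The part of $4B_i$ where $r\leq\ell/8$ is covered by neighbouring balls $B_{i'}$. On the rest, use interior estimates for $PR=(Pw-G)-e$. For $s_i>s_0+10\ell$ this gives
\[S_i\leq\tfrac12\max_{|x_{i'}-x_i|\leq2\ell}S_{i'}+CE_i+C\ell^{-n/2}\|e^\psi R\|_{L^2(\{|\cdot-x_i|<2\ell,\ r>\eps\ell/2\})}.\]
For $s_i\leq s_0+10\ell$ we have $S_i\leq d^C\fh$, and in general $S_i=O(e^{\tau s_i})$. Iterating the inequality therefore bounds $S_i$ by a sum of its last two terms at the points $x_{i'}$, with weights $Ce^{-|x_i-x_{i'}|/C\ell}$, plus $d^C\fh\,e^{-(s_i-s_0)/C\ell}$. By Young's inequality,
\begin{equation}\label{Sbound}
\fS:=\Bigl(\sum_{s_i>s_0+1/(2\tau)}\ell^{n-2}\frac{(S_i+E_i)^2}{L(s_i)^2}\Bigr)^{1/2}\lesssim\ell^{-1}\|L^{-1}e^\psi R\|_{L^2(\{\eps\ell/2<r<2\ell\})}+\fr.
\end{equation}
By Lemma \ref{inner}(a) on $B_i$, we also have $e^\psi|R|\lesssim S_i+E_i$ over $\frac12B_i$, where $r\geq\E^{3\delta_1}$.

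\emph{Step 4: the source created by the tube.} Let $\chi$ be a smooth function of $\log(1/r)/L$ which is $1$ for $r\geq\E^{\delta_1}$ and $0$ for $r\leq\E^{2\delta_1}$. Then $|\nabla\chi|\lesssim1/(rL)$, and $\nabla\chi$ is supported in $\mathcal T:=\{\E^{2\delta_1}\leq r\leq\E^{\delta_1}\}$. Let $\chi_0(s)$ increase from $0$ to $1$ on $(s_0+1/\tau,s_0+2/\tau)$, and put
\[\tilde w:=\chi_0(h+\chi R),\qquad f:=\chi_0[P,\chi]R.\]
Then
\[P\tilde w-G-f=\chi_0\chi(Pw-G)+\chi_0(1-\chi)e+(\chi_0-1)G+[P,\chi_0]\bigl(\chi w+(1-\chi)h\bigr).\]
By \eqref{Pw}, \eqref{hbounds} and the inequality $\E_0^{\delta_1/2}\leq\ell$,
\begin{equation}\label{rest}
\|e^\psi(P\tilde w-G-f)\|_{-1}\lesssim\fr.
\end{equation}

Apply the Caccioppoli inequality to $R$ near $x_i$, with a logarithmic cut-off supported in $\{\E^{3\delta_1}\leq r\leq\E^{\delta_1/2}\}$. This tube is so thin that the tangential cut-off, the lower order terms and $PR$ contribute less than the logarithmic cut-off does. Hence
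\[\int_{\mathcal T\cap\{|\cdot-x_i|<\ell/20\}}e^{2\psi}\Bigl(|\nabla R|^2+\frac{|R|^2}{r^2L^2}\Bigr)\lesssim\ell^{n-2}\frac{(S_i+E_i)^2}{L(s_i)}.\]
On $\mathcal T$ we have $\tau+r^{-1/2}\leq1/(rL)$. So the weak form of the commutator and the Cauchy--Schwarz inequality give
\begin{equation}\label{fdual}
|\langle e^\psi f,Z\rangle|\lesssim\fS\,[Z],\qquad[Z]^2:=\int_{\mathcal T}\Bigl(L|\nabla Z|^2+\frac{|Z|^2}{r^2L}\Bigr).
\end{equation}
The logarithmic Hardy inequality in the normal discs gives $[Z]\lesssim\|L^{1/2}Z\|_1$.

Solutions satisfy a better bound. Fix a large $K$, so that $\mathcal P:=e^\psi Pe^{-\psi}+K\tau^2$ is coercive for $\|\cdot\|_1$, also after conjugation by $L^{1/2}$. We claim that
\begin{equation}\label{regdual}
Z\in W_0^{1,2},\quad\|\mathcal P^tZ\|_{L^2}\leq\tau\quad\Longrightarrow\quad[Z]\lesssim1.
\end{equation}
Coercivity gives $\|Z\|_1\lesssim1$, and hence $\|PZ\|_{L^2}\lesssim\tau$. Let $I(\rho):=\int_{r<\rho}|\nabla Z|^2$. Let $Z_\rho$ be the average of $Z$ over each component of the normal annulus $\{\rho<r<2\rho\}$, regarded as a function on the axis. Test $PZ$ with $Z-Z_\rho$ multiplied by the square of a radial cut-off. By the Poincar\'e inequality and $\|r^{-1/2}Z\|_{L^2(r<2\rho)}\lesssim\rho^{1/4}$,
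\[I(\rho)\leq C\bigl(I(2\rho)-I(\rho)\bigr)+C(\tau\rho)^{1/4}\qquad\text{for }\rho\leq1/\tau.\]
Hole filling gives $I(\rho)\lesssim(\tau\rho)^a$ for some $a>0$. Now $\|Z_\rho-Z_{\rho/2}\|_{L^2}^2\lesssim I(2\rho)$ and $\|Z_{1/\tau}\|_{L^2}\lesssim\tau\|Z\|_{L^2}\lesssim1$. So $Z_\rho$ converges to some $Z_0$ with $\|Z_0\|_{L^2}\lesssim1$, and $\int_{r<1/\tau}r^{-2}|Z-Z_0|^2\lesssim1$. On $\mathcal T$ we have $r\leq\tau^{-2}$, and $L$ is comparable to $\log(1/r)$. Summation over dyadic annuli gives \eqref{regdual}.

\emph{Step 5: absorption.} Solve $(P+K\tau^2)w_1=f$ with $e^\psi w_1\in W_0^{1,2}$. By \eqref{fdual}, coercivity, and duality with \eqref{regdual},
\[\|L^{-1/2}e^\psi w_1\|_1+\tau\|e^\psi w_1\|_{L^2}\lesssim\fS.\]
Apply Proposition \ref{lin} to $\tilde w-w_1$. Since $P(\tilde w-w_1)-G=(P\tilde w-G-f)+K\tau^2w_1$, \eqref{rest} gives $\fF\lesssim\fS+\fr$. By part (i) and \eqref{gain},
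\begin{equation}\label{Rbound}
\|L^{-1}e^\psi(\tilde w-h)\|_1\lesssim(\fS+\fr)/\log\tau.
\end{equation}
Where $r>\eps\ell/2$ we have $R=\tilde w-h+(1-\chi_0)w$. Radial integration in the normal discs gives $\ell^{-1}\|Z\|_{L^2(r<2\ell)}\lesssim(\log(1/\ell))^{1/2}\|Z\|_1$ for every $Z$. So \eqref{Sbound} and \eqref{Rbound} imply
\[\fS\lesssim\frac{(A'\log d)^{1/2}}{\log\tau}(\fS+\fr)+\fr.\]
As $d_0$ is large, $\fS+\fF\lesssim\fr$. Proposition \ref{lin}(ii) now gives $\fh\leq d^C\fd+\ell d^C\fh$. As $A'$ is large, \eqref{boot} follows.

From now on $s_0=0$, so that $\fh+\fS+\fF\leq d^C\fd$. By \eqref{Rbound}, interior estimates and the bound on $\fS$,
\begin{equation}\label{close}
\sn\,\G(u,m_h)\circ\Psi\leq d^C\fd Le^{-\psi}\ \text{ if }r\leq d^{-2},\qquad|R|\leq d^C\fd Le^{-\psi}\ \text{ if }r\geq\ell/10.
\end{equation}
For $s\leq3/\tau$ these bounds follow directly from (iii) and the bound on $\fh$.

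\emph{Step 6: the new chart.} Call a series \emph{controlled} if it has slope at most $Cd^A$ and its coefficients of order at most $(1-\delta_1)\tau-C$ are bounded by $(d/\lambda)^C\fd$. By \eqref{markov} and Cauchy's estimates, the operations in Lemma \ref{formal} preserve this property, as does division by a fixed power of $t$. The series $\sfb[X]$ is controlled by Step 1, and $\sw/t$ is controlled by Proposition \ref{lin}(iii).

We claim that $\eta/t$ is controlled. By \eqref{formalw}, modulo $T^{2d-C}$ we have
\[t^N\Delta[X+(0,\sw)]=\hat u^o\circ\widehat\Psi-(D\hat u^o\circ\widehat\Psi)\eta.\]
Compare the coefficients of $\varrho^{2N-2}$ at $\partial\Sp$. On the left we get $t^N\Delta_{2N-2}[X]$ plus a linear differential expression in $\sw$, and this is controlled. The first term on the right contributes nothing. In the second we may replace $D\hat u^o\circ\widehat\Psi$ by $Dm^o\circ\Psi$. The resulting linear map of $\eta$, with values in $L^2(\Theta)$, is $t^{N-1}$ times a small holomorphic perturbation of $\eta^z\mapsto\Re(Nc\beta e^{-i\theta}\eta^z)$. The latter map is injective, so there is a holomorphic left inverse of norm $O(|t|^{1-N}/|c|)$. This proves the claim.

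By Lemma \ref{formal}, $(X^+-X)/t$ is controlled. Put $d'':=\lfloor(1-2\delta_1)\tau\rfloor\geq d'$, and let $\Xi'-\Xi$ be the sum of its terms of order less than $d''$. Then $X'$ is correct to order $d''$, and (i) holds because $A$ is large. Also $\|t^{-N}(\Xi'-\Xi)\|_\lambda\leq(d/\lambda)^C\fd\leq d^{-2}$, which gives (ii).

Write $X'-X=(\dot\Psi,\dot U)$. This difference and its first derivatives are at most $\E^{1-\delta}$. The function
\[q:=\dot U-(Dm\circ\Psi)\dot\Psi-h/\sn\]
is holomorphic on $\{|\zeta|\leq1\}$, is bounded there by $\E_0^{1-\delta}$, and vanishes to order $d''$. Hence $|q|\leq\E_0^{1-\delta}T^{(1-\delta_1)d''}$ for real $T$. The sheets of $m_h$ are $C^{1,1/2}$, so where $r\geq\E^{1-2\delta}$ each sheet of $m_{X'}$ is within $|q|+\E^{5/4}$ of the corresponding sheet of $m_h$. Where $r\leq\E^{1-2\delta}$ the same bound holds up to a constant for any matching, since there $|m_h^o|\leq\E^{5/4}$. Finally, $(1-\delta_1)d''\geq(1+3\delta/4)d$. Combining these bounds with \eqref{close} gives (iii) for $X'$ and $d'$. \qed

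\subsection{Proofs of Theorems \ref{main} and \ref{thm:uc} and of the Corollaries}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:uc}]
Iterate Proposition \ref{step}. The orders $d_j$ grow geometrically, so $\prod_j(1+d_j^{-1/10})<\infty$ and the radii decrease to some $\lambda_\infty>0$. The charts converge in $\|\cdot\|_{\lambda_\infty}$ to a chart $X$. By \eqref{Delta}, the holomorphic functions $\Delta_j[X]$ with $j<2N$ vanish to infinite order, so they vanish identically. Hence, near $0$, $m_X^o$ vanishes on the Lipschitz graph $\Gamma_X$, and $|Dm_X^o|$ is comparable to $\operatorname{dist}(\cdot,\Gamma_X)^{N-1}$.

By (iii), the graph of $m_X$ is contained in that of $u$ near $0$. The two values of $m_X$ differ on a dense set, so $u=m_X$. Thus $\K_u=\Gamma_X$ near $0$, and the frequency equals $N$ along it.

If $N\notin\Z$, the cover is connected. Every point of $\Gamma_X$ is then a branch point, and (F3) gives analyticity. If $N\in\Z$, the two sheets are $C^1$ and solve the equation off $\Gamma_X$, so they are analytic solutions across it. Then $\Gamma_X\subseteq\{D^{N-1}v=0\}$, and the differential of $D^{N-1}v$ at $0$ has rank two. So $\Gamma_X$ lies in an analytic graph over the $y$-plane, and coincides with it near $0$.
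\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal J_u$ be the set of points of $\K_u$ which have no neighbourhood in which the conclusions hold. It is relatively closed. Near a point of frequency $3/2$, (F2) shows that every point of $\K_u$ is a branch point of frequency $3/2$, and (F3) applies. So $\mathcal J_u$ contains no such point. By Theorems \ref{thm:exp} and \ref{thm:uc}, $\dim_\Ha(\mathcal J_u\cap\K^N)\leq n-3$ for each $N\in\{2,\frac52,\dots\}$. The remaining points form a set of dimension at most $n-3$ by (F2).
\end{proof}

\begin{proof}[Proofs of Corollaries \ref{cor:stable} and \ref{cor:stable2}]
In each case the conclusion describes a relatively open set of points, so it suffices to bound the dimension of the complement.

Let $V$ be as in Corollary \ref{cor:stable}. By \cite[Theorem 1.3]{WZ}, outside a set of dimension at most $n-3$ every singular point has a tangent cone which is a sum of hyperplanes. By the sheeting theorems \cite[Theorem 5]{Bel} and \cite[Theorem 1.9]{WZ}, with the improvement in \cite[Section 1.2]{Sta}, near such a point $V$ is a sum of stationary multi-valued $C^{1,\alpha}$ graphs over these hyperplanes. If the density is less than three and the point is not immersed, there is a single two-valued graph, and Theorem \ref{main} applies.

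Let $V$ be as in Corollary \ref{cor:stable2}. By \cite[Theorem D]{KW21}, outside a relatively closed set of dimension at most $n-3$, each point of density less than three is an immersed point, a junction of five sheets, or a point near which $V$ is a two-valued $C^{1,1/2}$ graph. Apply Theorem \ref{main} in the last case.
\end{proof}

\section{Applications to the Thin Obstacle Problem}\label{sec:top}

Let $u$ be a Lipschitz function on $B_1\cap\{x_n\geq0\}$ which minimises the area of its graph, among functions that are non-negative on $\{x_n=0\}$ and have the same values on $\partial B_1$. Its \emph{free boundary} $\Gamma(u)$ is the relative boundary of $\{u=0\}\cap\{x_n=0\}$ in $B_1\cap\{x_n=0\}$. Focardi and Spadaro \cite{FoS} proved that $\Gamma(u)$ is countably $(n-2)$-rectifiable.

\begin{cor}
Outside a relatively closed set of dimension at most $n-3$, $\Gamma(u)$ is an analytic $(n-2)$-dimensional submanifold.
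\end{cor}

\begin{proof}
Extend $u$ evenly and put $\tilde u:=\mb u+\mb{-u}$. We may assume that $u\not\equiv0$. By \cite{FoS} and \cite[Section 4.2]{Sta}, $\tilde u$ is a solution and $\Gamma(u)\subseteq\K_{\tilde u}$.

Let $x\in\Gamma(u)\setminus\mathcal J_{\tilde u}$. The tangent space to $\K_{\tilde u}$ at $x$ is invariant under reflection in $\{x_n=0\}$, so it either contains $e_n$ or is orthogonal to $e_n$. Suppose it contains $e_n$. By (F2), a tangent map of $u$ at $x$ is then independent of $x_n$. It is harmonic in $\{x_n>0\}$, non-negative, and zero at the origin, so it vanishes identically. This is a contradiction. By symmetry, $\K_{\tilde u}$ therefore lies in $\{x_n=0\}$ near $x$.

So $\K_{\tilde u}$ divides a small ball in $\{x_n=0\}$ into two parts, on each of which $u$ is either positive or identically zero. As $x\in\Gamma(u)$, it is positive on at least one of them. Hence $\Gamma(u)=\K_{\tilde u}$ near $x$.
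\end{proof}

\appendix
\section{Models and Polynomials}\label{app}

\subsection{Proof of Lemma \ref{models}}
Complexify $\bar z$ to an independent variable $z_*$. We seek $\Psi=(\xi,\xi_*,y)$ and $X=(\Psi,a\circ\Psi+V)$, holomorphic in $(z^{1/2},z_*^{1/2},y)$. We require the components of $X_z$ and $X_{z_*}$ orthogonal to the vectors $X_{y_i}$ to be null. Near the flat solution $\xi=z$, $\xi_*=z_*$, $a=V=0$, these two conditions can be solved as
\[(\xi_*)_z=F(Da\circ\Psi,\xi_z,V_z,\Psi_y,V_y),\qquad\xi_{z_*}=F_*(Da\circ\Psi,(\xi_*)_{z_*},V_{z_*},\Psi_y,V_y).\]
Here $F$ and $F_*$ are analytic and vanish to second order at the flat solution.

The conditions say that $g^{zz}=g^{z_*z_*}=0$. So the equation $\M=0$ takes the form
\[4V_{zz_*}+\Delta_yV=Q,\]
where $Q$ is a sum of terms of three kinds. The first is $-g^{ij}(Da+D_xV)D_{ij}a$. The second is a second derivative of $V$ times a coefficient which vanishes at the flat solution. The third is a second derivative of $\Psi$ times a coefficient which is $O(D_xV)$. Only the second derivatives $\partial_z\partial_{z_*}$, $\partial_z\partial_y$, $\partial_{z_*}\partial_y$ and $\partial_y^2$ occur; call these \emph{allowed}.

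We prescribe $\xi=z+\gamma(y)$ and $V=\frac12z^Nf(z,y)$ on $\{z_*=0\}$, and the conjugate data on $\{z=0\}$. Work on the domain where $\mathsf d:=1-\max|y_i|-K(|z|+|z_*|)>0$. Use the norm of Nagumo type which bounds a function, its first derivatives in $(z,z_*,y)$, and $\mathsf d^{1/2}$ times its allowed second derivatives. Let $I$ and $I_*$ denote integration from zero in $z$ and $z_*$.

Consider a function bounded by $\mathsf d^{-\sigma}$, with $\sigma\in\{\frac12,\frac32,\frac52\}$. A $y$-derivative raises $\sigma$ by one. Each of $I$ and $I_*$ replaces $\sigma$ by $(\sigma-1)_+$ and gains a factor $C/K$. So $4+\Delta_yII_*$ is invertible on functions bounded by $\mathsf d^{-1/2}$ if $K$ is large, and $II_*$ maps these functions into our space. The functions $IF$ and $I_*F_*$ also lie in our space, since $\partial_{z_*}F$, $\partial_yF$ and their conjugates contain only allowed derivatives. The integrated equations can now be solved by the analytic implicit function theorem. We obtain a unique small solution, which depends analytically on $(a,\gamma,f)$, whether or not $\M(a)=0$.

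Uniqueness shows that the solution is real, and gives the stated covariance. The two sheets correspond to $\pm f$, and for $N\notin\Z$ they are exchanged by $z^{1/2}\mapsto-z^{1/2}$. A fixed rescaling makes the model defined over $B_1$, and this determines $R$. Boundedness of the first derivatives excludes terms of degree one in $z^{1/2}$ or $z_*^{1/2}$.

Suppose $\M(a)=0$. Then the first term of $Q$ is $O(D_xV)$. So $V=0$ when $f=0$, and the iteration for $V$ preserves vanishing to order $2N$ in $(z^{1/2},z_*^{1/2})$. This proves (b). Moreover
\begin{equation}\label{Vint}
V(a,\gamma,f)=\int_0^1\partial_fV(a,\gamma,\sigma f)\,f\,d\sigma,
\end{equation}
and $\partial_fV(0)f$ is the harmonic function with Goursat data $z^Nf$. So $V-\Re(cz^N)$ is $O(\eps\mu)$ and vanishes to order $2N$ in $(z^{1/2},z_*^{1/2})$. Since $m=a+V\circ\Psi^{-1}$, Cauchy's estimates give (a).

In (c), $\Psi$ changes by $O(S/\mu)$, $V$ changes by $O(S)$ because of \eqref{Vint}, and $m-a$ has Lipschitz constant $O(\mu)$. Hence $\G(m',m)=O(S)$. Differentiating \eqref{Vint} gives the limit. The change in $a$ alters $V\circ\Psi^{-1}$ only by $O(\mu S)$. The change in $\gamma$ contributes $-D\hat\phi\cdot(\dot\gamma,0)+O(|z|^N)$. Each contribution is harmonic, being a limit of normalised differences of solutions. \qed

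\subsection{Proof of \eqref{markov}}
Each component of $\Sp$ is a compact piece, with non-empty interior, of a maximal totally real submanifold of a smooth irreducible algebraic variety. So it is not pluripolar in that variety. By Sadullaev's theorem \cite{Sad}, every polynomial satisfies $|F|\leq C^{\deg F}\sup_\Sp|F|$ on a fixed complex neighbourhood of $\Sp$ in the variety. Cover $\Sp$ by finitely many small closed cubes in analytic coordinates. On each of them, $F$ is within $C\sup_\Sp|F|$ in $C^M$ of its Taylor polynomial of degree $C\deg F$. The classical Markov inequality on cubes then gives $\|F\|_{C^M}\leq C(1+\deg F)^C\sup_\Sp|F|$. In particular $|F|\geq\frac12\sup_\Sp|F|$ on a set of measure at least $C^{-1}(1+\deg F)^{-C}$, and \eqref{markov} follows. \qed

\end{document}
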